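\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gog}{\mathfrak{g}}
\newcommand{\gop}{\mathfrak{p}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\rmm}{\mathrm{m}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Lip}{\mathrm{Lip}}
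\newcommand{\T}{\mathrm{T}}
\newcommand{\dX}{{\dot X}}
\newcommand{\tomega}{{\tilde\omega}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Random walks on nilmanifolds]{Quantitative equidistribution of random walks on nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a random walk by affine maps on a nilmanifold, with a finite exponential moment, whose linear part on the maximal torus factor is ergodic and has semisimple Zariski closure. We prove that any failure of equidistribution is visible on the maximal torus factor, with polynomial loss. Nothing is assumed about the step of the nilmanifold or about the growth of the action on its center.

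As a consequence, the theorem of Bourgain, Furman, Lindenstrauss and Mozes extends from tori to all nilmanifolds.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}
\subsection{Main results}

Let $X=G/\Gamma$ be a nilmanifold, so that $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice. Write $\gog$ for the Lie algebra of $G$ and $\rmm_X$ for the Haar probability measure. The projection onto the maximal torus factor is
$$\pi:X\to X_\ab=G/[G,G]\Gamma\cong\bT^d.$$

The group $\Aut(X)$ consists of the automorphisms of $G$ that map $\Gamma$ onto itself. An element $g=(u,\sigma)$ of $\Aff(X)=G\rtimes\Aut(X)$ acts on $X$ by $x\Gamma\mapsto u\sigma(x)\Gamma$. Its derivative is $Dg=\Ad_u\circ\,\mathrm{d}\sigma\in\GL(\gog)$. It induces an affine map of $X_\ab$, whose linear part lies in $\GL(d,\bZ)$.

A probability measure $\mu$ on $\Aff(X)$ defines a random walk. If the initial law is $\nu$, then the law after $n$ steps is $\mu^n*\nu$, where $\mu^n$ is the $n$-th convolution power. We fix a Riemannian metric on $X$ and compare probability measures using the Wasserstein distance
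$$\cW(\nu,\nu')=\sup\Big\{\int F\di\nu-\int F\di\nu'\ :\ F:X\to\bR\text{ is $1$-Lipschitz}\Big\}.$$

\begin{definition}\label{AdmDef}
Let $\Sigma\subset\GL(d,\bZ)$ be the group generated by the linear parts on $X_\ab$ of the elements of $\supp\mu$. We call $\mu$ {\bf admissible} if:
\begin{enumerate}
\item[(A1)] $\int\|Dg\|^\beta\di\mu(g)<\infty$ for some $\beta\in(0,1]$;
\item[(A2)] The Zariski closure of $\Sigma$ is semisimple;
\item[(A3)] No non-trivial character of $X_\ab$ has a finite $\Sigma$-orbit.
\end{enumerate}
\end{definition}

Semisimple groups are allowed to be disconnected and to have compact factors. Condition (A3) says that $\Sigma$ acts ergodically on $X_\ab$. The main theorem of this paper is the following.

\begin{theorem}\label{LiftThm}
Let $\mu$ be an admissible measure on $\Aff(X)$. There are constants $C,c>0$ such that, for every probability measure $\nu$ on $X$ and every $n\geq0$,
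$$\cW(\mu^n*\nu,\rmm_X)\leq Ce^{-cn}+Ce^{Cn}\,\cW(\pi_*\nu,\rmm_{X_\ab})^c.$$
In particular, $\mu^n*\delta_x$ converges to $\rmm_X$ if and only if its projection converges to $\rmm_{X_\ab}$. One convergence is exponentially fast if and only if the other is.
\end{theorem}

For walks by automorphisms the obstruction can be made explicit. We use the following notation for a measure on $\GL(d,\bZ)$ with a finite exponential moment, whose support generates a group $\Sigma$ with semisimple Zariski closure.
\begin{itemize}
\item $\Sigma^\circ$ is the intersection of $\Sigma$ with the identity component of its Zariski closure, and $E$ is the real algebra spanned by $\Sigma^\circ$.
\item $V_0\subset\bR^d$ is the subspace of vectors with bounded $\Sigma$-orbit.
\item $\lambda_*>0$ is the smallest of the top Lyapunov exponents on the irreducible $\Sigma$-submodules of $\bR^d$ that are not contained in $V_0$.
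\end{itemize}
Characters of $\bT^d$ are written as integer row vectors $a$, with maximum norm $|a|$. When $a\neq0$, the annihilator $(aE)^\perp$ is a proper rational $\Sigma^\circ$-invariant subspace of $\bR^d$.

\begin{theorem}\label{DiophThm}
Let $\mu$ be an admissible measure on $\Aut(X)$ and let $0<\lambda<\lambda_*$. There is $C>0$ with the following property. Suppose that $x\in X$, $t\in(0,\frac12)$, $n\geq C\log\frac1t$ and
$$\cW(\mu^n*\delta_x,\rmm_X)>t.$$
Then there are $a\in\bZ^d\setminus\{0\}$, an integer $q\geq1$ and $v\in V_0$, with $|a|,q,|v|\leq t^{-C}$, such that $\pi(x)$ is within distance $e^{-\lambda n}$ of the image in $\bT^d$ of
$$\tfrac1q\bZ^d+v+(aE)^\perp.$$
\end{theorem}

Recall that $\Sigma$ is {\bf strongly irreducible} if it preserves no finite union of proper non-zero subspaces of $\bR^d$. In this case only rational points of $X_\ab$ can slow the walk down.

\begin{corollary}\label{IrrCor}
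Let $\mu$ be a measure on $\Aut(X)$ satisfying (A1). Assume that $d\geq2$ and that $\Sigma$ is strongly irreducible. Let $\lambda>0$ be less than the top Lyapunov exponent on $X_\ab$. Then there are $C,c>0$ such that:
\begin{enumerate}
\item If $t\in(0,\frac12)$, $n\geq C\log\frac1t$ and $\cW(\mu^n*\delta_x,\rmm_X)>t$, then $\pi(x)$ is within $e^{-\lambda n}$ of a rational point of denominator at most $t^{-C}$;
\item If $\pi(x)$ is irrational, then $\mu^n*\delta_x\to\rmm_X$. The convergence is exponentially fast if, for some $\kappa>0$, one has $\dist(\pi(x),\frac1q\bZ^d)\geq\kappa q^{-1/\kappa}$ for all $q\geq1$;
\item If $\rmm_O$ is the uniform measure on a finite invariant set $O$ whose points project to elements of order $q$ in $X_\ab$, then $\cW(\rmm_O,\rmm_X)\leq Cq^{-c}$.
\end{enumerate}
\end{corollary}

Semisimplicity is required only on $X_\ab$. For example, the corollary applies to the Nielsen generators of $\Aut(F_d)$ acting on the free nilmanifold of any step. On the other hand, (A2) cannot be omitted.

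\begin{proposition}\label{CounterProp}
There are a nilmanifold $X$, a measure $\mu$ on $\Aut(X)$ satisfying (A1) and (A3), and a probability measure $\nu\neq\rmm_X$, such that $\mu*\nu=\nu$ and $\pi_*\nu=\rmm_{X_\ab}$.
\end{proposition}

\subsection{Background}\label{SecBackground}

Benoist and Quint \cite{BQ11,BQ13a,BQ13b} classified stationary measures and orbit closures on homogeneous spaces, for groups whose Zariski closure is semisimple without compact factors. Their work covers automorphisms of nilmanifolds, but gives no rate of convergence.

On tori a rate is known. Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM11} proved quantitative equidistribution for strongly irreducible groups with a proximal element. He and de Saxc\'e \cite{HS22} dispensed with proximality, and later treated all semisimple groups \cite{HS}. The latter result is Theorem \ref{DiophThm} for tori, and we use it as a black box. Strongly irreducible affine walks on tori were studied by He, Lakrec and Lindenstrauss \cite{HLL22a}. For effective results on quotients of simple Lie groups, see B\'enard and He \cite{BH}.

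On a nilmanifold one expects the maximal torus factor to decide. This is so for polynomial sequences, by Green and Tao \cite{GT12}, and for the spectral gap in $L^2$, by Bekka and Guivarc'h \cite{BG15}. A spectral gap, however, does not control the walk from a given starting point.

The closest earlier work is that of He, Lakrec and Lindenstrauss \cite{HLL22b}. They lift quantitative equidistribution through a central torus extension, provided that the exponential growth rate of the action on the fiber is small compared with the relative spectral gap. This covers Heisenberg nilmanifolds, where the action on the center is finite. To our knowledge, the case of a general nilmanifold has remained open. Theorems \ref{LiftThm} and \ref{DiophThm} settle it for semisimple walks. For affine walks, Theorem \ref{LiftThm} reduces the question to the torus, and we add nothing to what is known there.

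Theorem \ref{LiftThm} is a random walk analogue of a result from Wang's work \cite{W18} on commuting automorphisms. He showed that, for a $\bZ^r$-action without virtually cyclic factors, $\rmm_X$ is the only invariant measure that projects to $\rmm_{X_\ab}$ \cite[Corollary 3.3]{W18}. His argument, like ours, is an induction along central torus bundles, in which the statement is strengthened by an auxiliary factor. The inductive hypothesis is used twice. It first makes the measure uniform on the base. Then information about the conditional measures is stored in the auxiliary factor, and the hypothesis is applied again to the base times this larger factor \cite[\S3, \S7]{W18}.

In \cite{W18} the new factor is an abstract one, generated by leafwise measures. Ours is a torus with a linear action, which allows us to obtain rates. We sample the conditional measures at finitely many points of a random polynomial sequence in the base, and record the alternating sum of their heights above a lift of that sequence. The usual choice of sample points would be the vertices of a cube, as in the cocycles of Host--Kra \cite{HK18} and Antol\'in Camarena--Szegedy \cite{CS}. We sample instead along solutions of Vinogradov's system of equations. This keeps the positivity that cubes have. It also produces test functions all of whose Fourier coefficients are small, and the theorem of He and de Saxc\'e rules out correlation with such functions.

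\subsection{Organization of paper}

Section \ref{SecPrelim} fixes notation and states the three theorems that we quote.

In Section \ref{SecInductive} we formulate the version of Theorem \ref{LiftThm} with an auxiliary torus. We prove it by induction, assuming an estimate for functions with a central frequency (Proposition \ref{CentralProp}), and derive the main results.

Section \ref{SecToral} treats joinings of two tori. This is used in Section \ref{SecCentral} to prove Proposition \ref{CentralProp}.

Section \ref{SecExample} contains an application to bracket polynomials and the proof of Proposition \ref{CounterProp}.

\section{Preliminaries}\label{SecPrelim}

The letters $C$ and $c$ denote positive constants that may change from line to line. They depend only on the manifolds involved, their metrics, the measure $\mu$, and $\lambda$ when it appears. We write $e(\theta)=e^{2\pi i\theta}$. The norm $\|F\|_\Lip$ is the sum of the supremum norm and the Lipschitz constant of $F$.

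\subsection{Central fibration}\label{SecFibration}

Let $G=G_1\supset G_2\supset\cdots\supset G_{s+1}=\{1\}$ be the lower central series, where $s$ is the step of $G$. These subgroups are rational. Their Lie algebras are denoted by $\gog_j$, and we put $G_0=G$, $\gog_0=\gog$.

The choice of metric only affects constants, so we use one that descends from a right invariant metric on $G$. Then $g\in\Aff(X)$ is $\|Dg\|$-Lipschitz. The torus
$$Z=G_s/(G_s\cap\Gamma)$$
acts freely and isometrically on $X$. The quotient $\dX=X/Z$ is a nilmanifold of step $s-1$, and $\dX_\ab=X_\ab$ if $s\geq2$. An element $g=(u,\sigma)$ acts linearly on $Z$ through $\sigma$, and
\begin{equation}\label{CentralEq}
g(z.x)=(gz).(gx),\qquad z\in Z,\ x\in X.
\end{equation}

For a function $F$ on $X$, let $F_\ab$ be its average along the fibers of $\pi$. We use the same notation when $F$ depends on further variables. Averaging along these fibers, or along $Z$, commutes with left translations. So it increases Lipschitz norms by at most a constant factor.

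Suppose a torus acts smoothly and isometrically on a compact manifold, and $F$ is a Lipschitz function on that manifold. For a character $k$, put $F_k(x)=\int e(-kz)F(z.x)\di z$. Then $F_k(z.x)=e(kz)F_k(x)$ and $\|F_k\|_\Lip\leq\|F\|_\Lip$. For every $K\geq1$, the Fej\'er kernel provides weights $\rho_k\in[0,1]$ such that
\begin{equation}\label{FejerEq}
\Big\|F-\sum_{|k|\leq K}\rho_kF_k\Big\|_\infty\leq CK^{-1/2}\|F\|_\Lip.
\end{equation}

The next lemma turns an almost uniform projection into a uniform one.

\begin{lemma}\label{Correction}
Let $\mu$ be a measure on $\Aff(X)$ satisfying (A1), and let $p:X\to X'$ be the quotient map by a connected normal rational subgroup. For every probability measure $\nu$ on $X$ there is a probability measure $\nu'$ on $X$ such that $p_*\nu'=\rmm_{X'}$ and
$$\cW(\mu^n*\nu,\mu^n*\nu')\leq Ce^{Cn}\,\cW(p_*\nu,\rmm_{X'})^\beta,\qquad n\geq0.$$
\end{lemma}

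\begin{proof}
Give $X'$ the quotient metric, so that $p$ is a Riemannian submersion, and put $\delta=\cW(p_*\nu,\rmm_{X'})$. By Kantorovich duality there are random points $x\in X$ and $y\in X'$, with laws $\nu$ and $\rmm_{X'}$, such that $\dist(p(x),y)$ has mean $\delta$. Choose measurably $x'\in p^{-1}(y)$ with $\dist(x,x')=\dist(p(x),y)$, and let $\nu'$ be the law of $x'$. As $X$ has bounded diameter,
$$\dist(gx,gx')\leq C\dist(gx,gx')^\beta\leq C\|Dg\|^\beta\dist(x,x')^\beta.$$
Now integrate, using $\int\|Dg\|^\beta\di\mu^n\leq(\int\|Dg\|^\beta\di\mu)^n$ and Jensen's inequality.
\end{proof}

\subsection{Polynomial sequences}\label{SecPoly}

The space of polynomials
$$\gop=\{m\mapsto v_0+mv_1+\cdots+m^sv_s\ :\ v_j\in\gog_j\}$$
is a Lie algebra of step $s$ under the pointwise bracket. The group $\exp\gop$ is the group of polynomial sequences $\bZ\to G$ adapted to the lower central series. Each of its elements has a unique expansion
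$$\omega(m)=h_0h_1^mh_2^{\binom m2}\cdots h_s^{\binom ms},\qquad h_j\in G_j,$$
and every choice of the $h_j$ occurs. The sequence takes values in $\Gamma$ if and only if all $h_j$ lie in $\Gamma$, and such sequences form a cocompact lattice. See \cite[\S6]{GT12} and \cite{HK18} for these facts.

We denote by $P(X)$ the quotient of $\exp\gop$ by this lattice. It has the following properties.

\begin{enumerate}
\item[(P1)] For $m\geq0$, the evaluation $\omega\mapsto\omega(m)$ maps $P(X)$ to $X$. It is $C(1+m)^s$-Lipschitz. It comes from a surjective homomorphism, so it sends $\rmm_{P(X)}$ to $\rmm_X$.

\item[(P2)] The map $\pi_P(\omega)=(\pi\omega(0),\pi\omega(1))$ identifies $P(X)_\ab$ with $X_\ab^2$. Indeed, the brackets $[v,v']$, $[v,mv']$ and $[mv,m^{j-1}v'']$, where $v,v'\in\gog$ and $v''\in\gog_{j-1}$, span the polynomials in $\gop$ with $v_0,v_1\in\gog_2$. Hence these polynomials form $[\gop,\gop]$.

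\item[(P3)] The rule $(g\omega)(m)=g(\omega(m))$ defines a homomorphism from $\Aff(X)$ to $\Aff(P(X))$. The derivative acts by $Dg$ on each coefficient $v_j$, and the action on $X_\ab^2$ is diagonal. So the image of an admissible measure is admissible.

\item[(P4)] The natural map $P(X)\to P(\dX)$ is equivariant. It comes from a homomorphism that is surjective both on groups and on lattices. Thus two points in the same fiber differ by multiplication by a polynomial of degree at most $s$ with values in the vector group $G_s$.
\end{enumerate}

We need the quantitative Leibman theorem of Green and Tao. The projection of $\omega\in P(X)$ to $X_\ab$ is a linear sequence, and in this case their theorem reads as follows.

\begin{theorem}\label{GreenTao}\cite[Theorem 2.9]{GT12}
For every nilmanifold $X$ there is $C>0$ with the following property. Let $\delta\in(0,\frac12)$, $M\geq1$ and $\omega\in P(X)$. Suppose that, for some Lipschitz function $F$,
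$$\Big|\frac1M\sum_{m=1}^MF(\omega(m))-\int F\di\rmm_X\Big|>\delta\|F\|_\Lip.$$
Then there is a character $k$ of $X_\ab$ with $0<|k|\leq\delta^{-C}$ and
$$\big\|k\big(\pi\omega(1)-\pi\omega(0)\big)\big\|_{\bR/\bZ}\leq\delta^{-C}/M.$$
\end{theorem}

\subsection{Vinogradov's system}\label{SecVino}

Fix $s\geq2$ and put $\Delta=s(s+1)/2$. Let $\cV_r(M)$ be the set of $\bfm=(m_1,\dots,m_{2r})\in\{1,\dots,M\}^{2r}$ such that
\begin{equation}\label{VinoSystem}
\sum_{i=1}^{2r}(-1)^im_i^j=0,\qquad j=0,1,\dots,s.
\end{equation}

\begin{theorem}\label{VMVT}\cite[Theorem 1.1]{BDG16}
If $r\geq\Delta$ and $\epsilon>0$, then $|\cV_r(M)|\leq C_{r,s,\epsilon}M^{2r-\Delta+\epsilon}$.
\end{theorem}

Let $\cC$ denote complex conjugation. Given complex numbers $a_1,\dots,a_M$, set
$$S(\alpha)=\sum_{m=1}^Ma_me(\alpha_1m+\cdots+\alpha_sm^s),\qquad\alpha\in\bT^s.$$
By orthogonality of characters,
\begin{equation}\label{MomentEq}
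\int_{\bT^s}|S|^{2r}=\sum_{\bfm\in\cV_r(M)}\prod_{i=1}^{2r}\cC^ia_{m_i}.
\end{equation}
The trigonometric polynomial $S^r$ has at most $r^sM^\Delta$ frequencies. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{MomentLower}
\int_{\bT^s}|S|^{2r}\geq r^{-s}M^{-\Delta}\Big|\sum_{m=1}^Ma_m\Big|^{2r}.
\end{equation}
If all $|a_m|\leq1$, then \eqref{MomentEq} with $r-1$ in place of $r$ gives
\begin{equation}\label{MomentUpper}
\int_{\bT^s}|S|^{2r}\leq|\cV_{r-1}(M)|\cdot\sup_\alpha|S(\alpha)|^2.
\end{equation}

\subsection{Linear walks on tori}

For a measure $\eta$ on a torus we write $\widehat\eta(a)=\int e(ax)\di\eta(x)$. The following is the main theorem of He and de Saxc\'e \cite{HS}. They measure distances with a quasi-norm adapted to the Lyapunov exponents, and we state only the resulting Euclidean estimate.

\begin{theorem}\label{HdS}\cite{HS}
Let $\mu$ be a probability measure on $\GL(d,\bZ)$ with a finite exponential moment. Assume that the group $\Sigma$ generated by its support has semisimple Zariski closure. For every $\lambda\in(0,\lambda_*)$ there is $C>0$ with the following property. Suppose that $x\in\bT^d$, $a\in\bZ^d\setminus\{0\}$, $t\in(0,\frac12)$, $n\geq C\log(|a|/t)$ and
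$$|\widehat{\mu^n*\delta_x}(a)|\geq t.$$
Then there are $\gamma\in\Sigma$, an integer $q\geq1$ and $v\in V_0$, with $q,|v|\leq(|a|/t)^C$, such that $x$ is within $e^{-\lambda n}$ of the image of $\frac1q\bZ^d+v+(a\gamma E)^\perp$.
\end{theorem}

The space $\gamma E$ depends only on the coset $\gamma\Sigma^\circ$. So $\gamma$ can be taken from a fixed finite set $\cR$ of coset representatives.

\section{The inductive argument}\label{SecInductive}

\subsection{Statement with an auxiliary torus}

Let $X$ be a nilmanifold and $B$ a torus, possibly a point. A probability measure $\mu$ on $\Aff(X)\times\Aut(B)$ will be called {\bf admissible} if its first marginal is admissible and its second marginal satisfies (A1) and (A2). We do not ask for (A3) on $B$. In particular, the action on $B$ may be trivial.

\begin{remark}\label{SemisimpleRmk}
Conditions (A1) and (A2) pass to products. Indeed, the Zariski closure of the joint linear action surjects onto the closure of each of the two actions, so its radical is trivial. They also pass from $X$ to $Z$, because $\gog_s$ is a quotient of the representation $(\gog/\gog_2)^{\otimes s}$.
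\end{remark}

\begin{theorem}\label{InductiveThm}
Let $\mu$ be an admissible measure on $\Aff(X)\times\Aut(B)$. There are $C,c>0$ with the following property. If $\nu$ is a probability measure on $X\times B$ whose projection to $X_\ab$ is $\rmm_{X_\ab}$, then for all Lipschitz functions $F$ on $X\times B$ and all $n\geq0$,
$$\Big|\int(F-F_\ab)\di(\mu^n*\nu)\Big|\leq Ce^{-cn}\|F\|_\Lip.$$
\end{theorem}

\subsection{The proof}

We argue by induction on the step. The dimensions of both $X$ and $B$ grow in the process. The main work is in the next proposition, which is proved in Section \ref{SecCentral}.

\begin{proposition}\label{CentralProp}
Let $X$ have step $s\geq2$, and assume that Theorem \ref{InductiveThm} holds for all nilmanifolds of smaller step. Let $\mu$ be an admissible measure on $\Aff(X)\times\Aut(B)$. Then there are $C,c>0$ with the following property.

Let $\nu$ be a probability measure on $X\times B$ whose projection to $\dX$ is $\rmm_\dX$. Let $\xi\neq0$ and $b$ be characters of $Z$ and $B$ with $|\xi|,|b|\leq e^{cn}$. Let $f$ be a function on $X$ with $\|f\|_\Lip\leq1$ and $f(z.x)=e(\xi z)f(x)$. Then
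$$\Big|\int f(x)e(bw)\di(\mu^n*\nu)(x,w)\Big|\leq Ce^{-cn}.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{InductiveThm}]
If $X$ is a torus, then $F=F_\ab$. Let $s\geq2$, assume the theorem for smaller steps, and normalize so that $\|F\|_\Lip\leq1$.

Let $\dot F$ be the average of $F$ along $Z$. The inductive hypothesis for $\dX\times B$ gives
$$\Big|\int(\dot F-F_\ab)\di(\mu^n*\nu)\Big|\leq Ce^{-cn}.$$
It remains to treat $F-\dot F$.

Let $p:X\times B\to\dX$ be the projection. Affine maps preserve $\rmm_{X_\ab}$, so $\mu^n*\nu$ projects to $\rmm_{X_\ab}$ for every $n$. The inductive hypothesis, applied to functions on $\dX$ alone, therefore says that
$$\cW\big(p_*(\mu^n*\nu),\rmm_\dX\big)\leq Ce^{-cn}.$$
Write $n=n_1+n_2$ with $n_2=\lfloor\epsilon n\rfloor$. Apply Lemma \ref{Correction} to $\mu^{n_1}*\nu$ on the nilmanifold $X\times B$. We obtain $\nu'$ with $p_*\nu'=\rmm_\dX$ and
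$$\cW(\mu^n*\nu,\mu^{n_2}*\nu')\leq Ce^{Cn_2}e^{-cn_1}.$$
Fix $\epsilon>0$ so small that this bound decays exponentially in $n$.

Now expand $F-\dot F$ by \eqref{FejerEq} for the action of $Z\times B$. The terms that are invariant under $Z$ vanish. Each other term has the form $f(x)e(bw)$ considered in Proposition \ref{CentralProp}. Hence, for $1\leq K\leq e^{cn_2}$,
$$\Big|\int(F-\dot F)\di(\mu^{n_2}*\nu')\Big|\leq CK^{-1/2}+CK^{\dim Z+\dim B}e^{-cn_2}.$$
Taking $K$ to be a small positive power of $e^{n_2}$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LiftThm}]
Apply Lemma \ref{Correction} to $\pi:X\to X_\ab$. It gives $\nu'$ with $\pi_*\nu'=\rmm_{X_\ab}$ and
$$\cW(\mu^n*\nu,\mu^n*\nu')\leq Ce^{Cn}\,\cW(\pi_*\nu,\rmm_{X_\ab})^\beta.$$
For every $F$, the integral of $F_\ab$ against $\mu^n*\nu'$ equals $\int F\di\rmm_X$. So Theorem \ref{InductiveThm}, with $B$ a point, gives $\cW(\mu^n*\nu',\rmm_X)\leq Ce^{-cn}$. This proves the inequality.

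In particular, for $0\leq m\leq n$,
\begin{equation}\label{TwoTimesEq}
\cW(\mu^n*\delta_x,\rmm_X)\leq Ce^{-cm}+Ce^{Cm}\,\cW\big(\pi_*(\mu^{n-m}*\delta_x),\rmm_{X_\ab}\big)^c.
\end{equation}
To lift convergence from $X_\ab$, let $n\to\infty$ and then $m\to\infty$. To lift exponential convergence, take $m=\lfloor\epsilon n\rfloor$ with $\epsilon$ small. The converse implications hold because $\pi$ is Lipschitz.
\end{proof}

\subsection{Diophantine obstructions}

\begin{proof}[Proof of Theorem \ref{DiophThm}]
Choose $m=\lceil C_1\log\frac1t\rceil$, with $C_1$ so large that the first term in \eqref{TwoTimesEq} is at most $t/2$. If $n\geq m$, it follows that
$$\cW(\mu^{n-m}*\delta_{\pi(x)},\rmm_{X_\ab})\geq t^{C_2}.$$
By \eqref{FejerEq}, there is a character $a$ with $0<|a|\leq t^{-C_3}$ at which the Fourier coefficient of $\mu^{n-m}*\delta_{\pi(x)}$ has modulus at least $t^{C_3}$.

Fix $\lambda'\in(\lambda,\lambda_*)$. If $n\geq C\log\frac1t$ with $C$ large, then Theorem \ref{HdS} applies with exponent $\lambda'$ at time $n-m$, and $\lambda'(n-m)\geq\lambda n$. The conclusion follows after replacing $a$ by $a\gamma$, where $\gamma\in\cR$.
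\end{proof}

\begin{proof}[Proof of Corollary \ref{IrrCor}]
A strongly irreducible subgroup of $\GL(d,\bZ)$ has semisimple Zariski closure; see \cite[\S8]{BQ11}. Since $d\geq2$, the group $\Sigma$ is infinite. By irreducibility, no non-zero vector or covector then has a bounded orbit. Thus (A3) holds and $V_0=0$. Moreover $\Sigma^\circ$ is irreducible, so $(aE)^\perp=0$ for $a\neq0$. Part (1) is now Theorem \ref{DiophThm}.

For the first claim in (2), fix $t$ and let $n\to\infty$ in (1). For the second, take $t=e^{-\epsilon n}$ with $\epsilon$ small.

For (3), suppose $\cW(\rmm_O,\rmm_X)>t$ with $t<\frac12$. As $\mu^n*\rmm_O=\rmm_O$, for each $n$ some $x\in O$ satisfies $\cW(\mu^n*\delta_x,\rmm_X)>t$. Letting $n\to\infty$ in (1) gives $q\leq t^{-C}$.
\end{proof}

\section{Case of a toral base}\label{SecToral}

In this section $A$ is a non-trivial torus, $B$ is a torus, and $\mu$ is an admissible measure on $\Aff(A)\times\Aut(B)$.

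If a probability measure on $A\times B$ projects to $\rmm_A$, then for each $b$ its Fourier coefficients at $(k,b)$ are square summable in $k$, by Bessel's inequality. The random walk improves this to a bound in $\ell^1$.

\begin{proposition}\label{ToralProp}
There are $C,c>0$ with the following property. If $\eta$ is a probability measure on $A\times B$ that projects to $\rmm_A$, and $b$ is a character of $B$ with $|b|\leq e^{cn}$, then
$$\sum_{|k|\leq e^{cn}}\big|\widehat{\mu^n*\eta}(k,b)\big|\leq C.$$
\end{proposition}

\subsection{The exceptional sets}

In this section only, we write $A\times B=\bT^d$, and the symbols $\Sigma$, $\Sigma^\circ$, $E$, $V_0$, $\lambda_*$, $\cR$ refer to the linear parts of the walk on this torus. By Remark \ref{SemisimpleRmk}, Theorem \ref{HdS} applies to these linear parts. All matrices in $\Sigma$ and $E$ are block diagonal. A character $k$ of $A$ is identified with $(k,0)$.

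The algebra $E$ is semisimple and defined over $\bQ$. Let $\iota\in E$ be the sum of the identity elements of those simple factors in which $\Sigma^\circ$ has unbounded image.

\begin{lemma}\label{IdemLemma}
We have $\iota V_0=0$. Moreover, $|k\iota|\geq c|k|^{-C}$ for every non-zero character $k$ of $A$.
\end{lemma}

\begin{proof}
Let $v\in V_0$. Then $\Sigma^\circ$ is bounded on the module $Ev$. A simple factor of $E$ that acts non-trivially on $Ev$ acts faithfully on it, so the image of $\Sigma^\circ$ in that factor is bounded. Hence $\iota v=0$.

If $k\iota=0$, then $k\Sigma^\circ=k(1-\iota)\Sigma^\circ$ is a bounded set of integer vectors, which contradicts (A3). The algebra $E\otimes\bC$ has finitely many central idempotents, and the automorphisms of $\bC$ permute them. So $\iota$ has algebraic entries. The lower bound is Liouville's inequality, applied to a non-zero entry of $k\iota$.
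\end{proof}

Choose a basis $\gamma_1,\dots,\gamma_l$ of $E$ inside $\Sigma^\circ$. For $a\in\bZ^d$ define a homomorphism
$$\phi_a:\bT^d\to\bT^l,\qquad\phi_a(x)=(a\gamma_1x,\dots,a\gamma_lx).$$
It is additive in $a$. When $k$ is a character of $A$, the map $\phi_k$ depends only on the $A$-coordinate.

Identify $E^*$ with $\bR^l$ by evaluation at $\gamma_1,\dots,\gamma_l$. Let $U\subset\bR^l$ be the hyperplane of functionals that vanish at $\iota$. For $Q\geq2$ and $\epsilon>0$, let $\cS(Q,\epsilon)$ be the image in $\bT^l$ of
$$\Big\{\frac pq+u+u'\ :\ p\in\bZ^l,\ 1\leq q\leq Q,\ u\in U,\ |u|\leq Q,\ |u'|\leq\epsilon\Big\}.$$
This set is closed and symmetric. The sum of four copies of it is contained in $\cS(Q^4,4\epsilon)$.

\begin{lemma}\label{SmallLemma}
For every non-zero character $k$ of $A$, every $\theta\in\bT^l$ and every $\epsilon\leq1$,
$$\rmm_A\{y:\phi_k(y)\in\theta+\cS(Q,\epsilon)\}\leq C(|k|Q)^C\epsilon.$$
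\end{lemma}

\begin{proof}
By Lemma \ref{IdemLemma}, there is a unit vector $v$ tangent to $A$ with $|k\iota v|\geq c|k|^{-C}$. The vector $h=(k\gamma_jv)_j\in\bR^l$ represents a functional whose value at $\iota$ is $k\iota v$. Therefore $\dist(h,U)\geq c|k|^{-C}$. Also $|h|\leq C|k|$.

Fix $y\in A$. The path $\tau\mapsto\phi_k(y+\tau v)-\theta$, for $\tau\in[0,1]$, lifts to a segment in $\bR^l$ with velocity $h$. At most $C(|k|Q)^C$ fractions $p/q$ with $q\leq Q$ lie within $Q+1$ of this segment. For each of them, the segment is within $\epsilon$ of $p/q+U$ during a time at most $2\epsilon/\dist(h,U)$. Averaging over $y$ proves the lemma.
\end{proof}

\subsection{Separation of frequencies}

We show that different values of $k$ draw their Fourier coefficients from almost disjoint parts of $\eta$. The translation parts of the walk are removed by taking differences, a device that we borrow from \cite{HLL22a}.

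\begin{proof}[Proof of Proposition \ref{ToralProp}]
Fix $\lambda\in(0,\lambda_*)$. Put $K=e^{c_0n}$ and $t=K^{-2d}$, where $c_0>0$ is small. The exponents $C_1,C_2$ below do not depend on $c_0$. We may assume that $K$ is large, as otherwise the sum has boundedly many terms. Fix $b$ with $|b|\leq K$. The zero frequency contributes at most $1$, so we only consider $a=(k,b)\neq0$ with $|k|\leq K$.

By the Cauchy--Schwarz inequality,
\begin{equation}\label{DiffEq}
\begin{split}
|\widehat{\mu^n*\eta}(a)|^2&\leq\int|\widehat{g_*\eta}(a)|^2\di\mu^n(g)\\
&=\iint\Big(\int e\big(a\,Dg\,(x-x')\big)\di\mu^n(g)\Big)\di\eta(x)\di\eta(x').
\end{split}
\end{equation}
Suppose the inner integral has modulus at least $t$. For small $c_0$, Theorem \ref{HdS} applies. So for some $\gamma\in\cR$, the point $x-x'$ is within $e^{-\lambda n}$ of $\frac1q\bZ^d+v+(a\gamma E)^\perp$, with $q$ and $v$ as in that theorem. The linear lift of $\phi_{a\gamma}$ has norm at most $CK$. It maps $\frac1q\bZ^d$ into $\frac1q\bZ^l$ and annihilates $(a\gamma E)^\perp$. By Lemma \ref{IdemLemma} it maps $V_0$ into $U$. Therefore
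\begin{equation}\label{RelationEq}
\phi_{a\gamma}(x-x')\in\cS:=\cS(Q,\epsilon),\qquad Q=K^{C_1},\quad\epsilon=K^{C_1}e^{-\lambda n}.
\end{equation}

Define
$$N_{k,\gamma}(x)=\{x':\phi_{a\gamma}(x-x')\in\cS\},\qquad\Omega_{k,\gamma}=\{x:\eta(N_{k,\gamma}(x))\geq t\}.$$
The relation \eqref{RelationEq} is symmetric. So for a fixed $\gamma$, the pairs that satisfy it have $\eta\times\eta$-measure at most $\eta(\Omega_{k,\gamma})^2+2t$. From \eqref{DiffEq} we obtain
\begin{equation}\label{CoefEq}
|\widehat{\mu^n*\eta}(k,b)|\leq\sum_{\gamma\in\cR}\eta(\Omega_{k,\gamma})+C\sqrt t.
\end{equation}

Fix $\gamma$. Choose a maximal family of points $x_i\in\Omega_{k,\gamma}$ whose sets $N_{k,\gamma}(x_i)$ are pairwise disjoint. It has at most $1/t$ members. By maximality, $\phi_{a\gamma}(\Omega_{k,\gamma})$ is covered by the sets $\phi_{a\gamma}(x_i)+\cS+\cS$.

Now let $a'=(k',b)$ be another of our frequencies, with $k'\neq k$. Then
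$$\phi_{a\gamma}-\phi_{a'\gamma}=\phi_{(k-k')\gamma},$$
and $(k-k')\gamma$ is a non-zero character of $A$ of norm at most $CK$. On $\Omega_{k,\gamma}\cap\Omega_{k',\gamma}$, this map takes values in at most $t^{-2}$ translates of $\cS(Q^4,4\epsilon)$. Since $\eta$ projects to $\rmm_A$, Lemma \ref{SmallLemma} yields
$$\eta(\Omega_{k,\gamma}\cap\Omega_{k',\gamma})\leq K^{C_2}e^{-\lambda n}.$$
There are at most $(3K)^d$ values of $k$. So for small $c_0$, inclusion--exclusion gives
$$\sum_k\eta(\Omega_{k,\gamma})\leq1+(3K)^{2d}K^{C_2}e^{-\lambda n}\leq2.$$
It remains to sum \eqref{CoefEq} over $k$, noting that $(3K)^d\sqrt t=3^d$.
\end{proof}

\begin{corollary}\label{ToralCor}
There are $C,c>0$ such that, for $\eta$ as in Proposition \ref{ToralProp}, for $|b|\leq e^{cn}$, and for every Lipschitz function $\Psi$ on $A$,
$$\Big|\int\Psi(y)e(bw)\di(\mu^n*\eta)(y,w)\Big|\leq C\sup_k|\widehat\Psi(k)|+Ce^{-cn}\|\Psi\|_\Lip.$$
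\end{corollary}

\begin{proof}
Expand $\Psi$ by \eqref{FejerEq} and apply Proposition \ref{ToralProp}.
\end{proof}

\section{Case of a central frequency}\label{SecCentral}

We now prove Proposition \ref{CentralProp}, and keep its notation. Put $r=\Delta+1$, with $\Delta$ as in \S\ref{SecVino}. Let $M$ be a positive integer to be chosen later, and write $\cV=\cV_r(M)$.

\subsection{The test functions}

For $\bfm\in\cV$ and $\tomega\in P(X)$, define
$$\Psi_\bfm(\tomega)=\prod_{i=1}^{2r}\cC^if(\tomega(m_i)).$$
Suppose $\tomega$ is multiplied by a polynomial $z(m)$ of degree at most $s$ with values in $G_s$. Then $\Psi_\bfm$ is multiplied by $e\big(\sum_i(-1)^i\xi z(m_i)\big)$, which is $1$ by \eqref{VinoSystem}. So by (P4), $\Psi_\bfm$ descends to a function on $P(\dX)$, for which we use the same symbol. By (P1),
\begin{equation}\label{PsiLipEq}
\|\Psi_\bfm\|_\Lip\leq CM^s.
\end{equation}

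Both $P(X)$ and $P(\dX)$ have maximal torus factor $X_\ab^2$. Let $\widehat\Psi_\bfm(k)$ denote the Fourier coefficients of $(\Psi_\bfm)_\ab$ on this torus. The next lemma is where we use that $G_s$ lies in the commutator subgroup.

\begin{lemma}\label{UniformLemma}
There is $\kappa\in(0,1)$, depending only on $X$, such that
$$\sum_{\bfm\in\cV}\sup_k|\widehat\Psi_\bfm(k)|\leq CM^{2r-\Delta-\kappa}.$$
\end{lemma}

\begin{proof}
Choose $\omega_1,\omega_2,\omega_3\in P(X)$ independently and uniformly. Then choose $\omega_4$ uniformly in the fiber of $\pi_P$ over $\pi_P\omega_2+\pi_P\omega_3-\pi_P\omega_1$. Write $\mathbb E$ for the expectation. We have
$$\sum_k|\widehat\Psi_\bfm(k)|^4=\mathbb E\,\Psi_\bfm(\omega_1)\overline{\Psi_\bfm(\omega_2)}\,\overline{\Psi_\bfm(\omega_3)}\Psi_\bfm(\omega_4).$$
Put $f^\square=f\otimes\bar f\otimes\bar f\otimes f$. Let $S(\alpha)$ be the exponential sum of \S\ref{SecVino} with coefficients $a_m=f^\square(\omega_1(m),\dots,\omega_4(m))$. Summing over $\bfm$ and using \eqref{MomentEq} and \eqref{MomentUpper}, we get
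\begin{equation}\label{FourthEq}
\sum_{\bfm\in\cV}\sum_k|\widehat\Psi_\bfm(k)|^4=\mathbb E\int_{\bT^s}|S|^{2r}\leq|\cV_{r-1}(M)|\cdot\mathbb E\sup_\alpha|S(\alpha)|^2.
\end{equation}

To bound the supremum, consider the connected rational subgroup
$$G^\square=\{(h_1,h_2,h_3,h_4)\in G^4:h_1h_2^{-1}h_3^{-1}h_4\in G_2\}$$
and the nilmanifold $X^\square=G^\square/(G^\square\cap\Gamma^4)$. The commutator of $(h,h,1,1)$ and $(h',1,h',1)$ is $([h,h'],1,1,1)$, and similarly in the other coordinates. It follows that $G^\square_j=G_j^4$ for $j\geq2$. So the first three coordinates identify $X^\square_\ab$ with $X_\ab^3$. On $X^\square$, the function $f^\square$ has Lipschitz norm at most $C$. It has mean zero, because $G^\square$ contains $G_s\times\{1\}^3$ and $\xi\neq0$.

By (P2), we can lift $\omega_1,\dots,\omega_4$ to $\exp\gop$ so that the relation between their projections holds in $(G/G_2)^2$. Together the lifts define a point of $P(X^\square)$.

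Choose $v\in\gog_s$ with $\xi v=1$. Given $\alpha\in\bR^s$, put
$$\omega_1^\alpha(m)=\exp\big((\alpha_1m+\cdots+\alpha_sm^s)v\big)\,\omega_1(m).$$
Then $(\omega_1^\alpha,\omega_2,\omega_3,\omega_4)$ again defines a point of $P(X^\square)$, and
$$S(\alpha)=\sum_{m=1}^Mf^\square\big(\omega_1^\alpha(m),\omega_2(m),\omega_3(m),\omega_4(m)\big).$$
As $s\geq2$, the projection of this sequence to $X^\square_\ab$ does not depend on $\alpha$. Its slope
$$\theta=\big(\pi\omega_j(1)-\pi\omega_j(0)\big)_{j=1,2,3}$$
is uniformly distributed in $X_\ab^3$.

By Theorem \ref{GreenTao}, we have $\sup_\alpha|S(\alpha)|\leq C\delta M$, unless $\|k\theta\|_{\bR/\bZ}\leq\delta^{-C}/M$ for some $k$ with $0<|k|\leq\delta^{-C}$. The latter event has probability at most $\delta^{-C_1}/M$. For large $M$, we take $\delta=M^{-c_1}$ with $c_1=1/(C_1+1)$ and obtain
$$\mathbb E\sup_\alpha|S(\alpha)|^2\leq CM^{2-c_1}.$$
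For bounded $M$ this estimate is trivial.

Finally, H\"older's inequality, \eqref{FourthEq} and Theorem \ref{VMVT} give
$$\sum_{\bfm\in\cV}\sup_k|\widehat\Psi_\bfm(k)|\leq|\cV|^{3/4}\big(C|\cV_{r-1}(M)|M^{2-c_1}\big)^{1/4}\leq C_\epsilon M^{2r-\Delta+\epsilon-c_1/4}.$$
The lemma follows with $\epsilon=\kappa=c_1/8$.
\end{proof}

\subsection{Enlarging the auxiliary torus}

Disintegrate $\nu=\int\nu_y\di\rmm_\dX(y)$, where $\nu_y$ is carried by the fiber of $X\times B\to\dX$ over $y$. For $g\in\Aff(X)\times\Aut(B)$, put
$$\Phi_g(y)=\int f(gx)e(b\,gw)\di\nu_y(x,w),\qquad I(g)=\int\Phi_g\di\rmm_\dX.$$
The quantity to be estimated in Proposition \ref{CentralProp} is $\int I(g)\di\mu^n(g)$.

Let $B'=Z\times B$, with its linear action, and let $b'=(\xi,b)$. For each $\bfm\in\cV$ we construct a probability measure $\eta_\bfm$ on $P(\dX)\times B'$.

Choose $\tomega\in P(X)$ uniformly, and let $\omega$ be its projection to $P(\dX)$. Given $\tomega$, choose independent points $(x_i,w_i)$ with laws $\nu_{\omega(m_i)}$, for $1\leq i\leq2r$. This is well defined, since each $\omega(m_i)$ has law $\rmm_\dX$. There are unique $z_i\in Z$ with $x_i=z_i.\tomega(m_i)$. We let $\eta_\bfm$ be the law of $(\omega,w')$, where
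$$w'=\sum_{i=1}^{2r}(-1)^i(z_i,w_i)\in B'.$$
This measure projects to $\rmm_{P(\dX)}$, and it does not depend on $g$.

\begin{lemma}\label{LinearLemma}
For every $g$ and every $\bfm\in\cV$,
$$\int\prod_{i=1}^{2r}\cC^i\Phi_g(\omega(m_i))\di\rmm_{P(\dX)}(\omega)=\int\Psi_\bfm(g\omega)\,e(b'\,gw')\di\eta_\bfm(\omega,w').$$
\end{lemma}

\begin{proof}
By conditional independence, the left hand side is the expectation of
$$\prod_{i=1}^{2r}\cC^i\big(f(gx_i)e(b\,gw_i)\big).$$
By \eqref{CentralEq}, $f(gx_i)=e(\xi\,gz_i)f\big((g\tomega)(m_i)\big)$. Since $g$ acts linearly on $B'$, the product equals $\Psi_\bfm(g\tomega)\,e(b'\,gw')$. Finally, $g\tomega$ projects to $g\omega$.
\end{proof}

\subsection{Getting decay}

\begin{proof}[Proof of Proposition \ref{CentralProp}]
Apply \eqref{MomentEq} and \eqref{MomentLower} with $a_m=\Phi_g(\omega(m))$, and integrate over $\omega\in P(\dX)$. By (P1), the mean of $\sum_ma_m$ is $MI(g)$. Jensen's inequality and Lemma \ref{LinearLemma} therefore give
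$$r^{-s}M^{2r-\Delta}|I(g)|^{2r}\leq\sum_{\bfm\in\cV}\int\Psi_\bfm(g\omega)\,e(b'\,gw')\di\eta_\bfm(\omega,w').$$
Integrating over $g$, we obtain
\begin{equation}\label{KeyEq}
M^{2r-\Delta}\int|I|^{2r}\di\mu^n\leq r^s\sum_{\bfm\in\cV}\Big|\int\Psi_\bfm(\omega)e(b'w')\di(\mu^n*\eta_\bfm)\Big|.
\end{equation}

By (P3) and Remark \ref{SemisimpleRmk}, $\mu$ induces an admissible measure on $\Aff(P(\dX))\times\Aut(B')$. This walk does not depend on $M$ or $\bfm$.

The nilmanifold $P(\dX)$ has step $s-1$, so Theorem \ref{InductiveThm} applies to $\eta_\bfm$. It allows us to replace $\Psi_\bfm$ by $(\Psi_\bfm)_\ab$ in \eqref{KeyEq}. We then apply Corollary \ref{ToralCor} to the projection of $\eta_\bfm$ to $X_\ab^2\times B'$. In view of \eqref{PsiLipEq}, there is $c_2>0$ such that, for $|b'|\leq e^{c_2n}$,
$$\Big|\int\Psi_\bfm(\omega)e(b'w')\di(\mu^n*\eta_\bfm)\Big|\leq C\sup_k|\widehat\Psi_\bfm(k)|+CM^s|b'|e^{-c_2n}.$$

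Insert this into \eqref{KeyEq}. Use Lemma \ref{UniformLemma} for the first term, and the bound $|\cV|\leq CM^{2r-\Delta+1}$ from Theorem \ref{VMVT} for the second. The result is
$$\int|I|^{2r}\di\mu^n\leq CM^{-\kappa}+CM^{s+1}|b'|e^{-c_2n}.$$
Assume $|b'|\leq e^{c_2n/4}$, and choose $M=\lceil e^{c_2n/(4s+4)}\rceil$. Then both terms decay exponentially in $n$. By H\"older's inequality, so does $|\int I\di\mu^n|$.
\end{proof}

\section{Examples of rigidity and non-rigidity}\label{SecExample}

\subsection{A nilmanifold with a large center}

Let $d\geq2$, and let $G$ be the set of triples $(u,v,w)$, where $u,v\in\bR^d$ and $w$ is a real $d\times d$ matrix. The product is
$$(u,v,w)(u',v',w')=(u+u',\ v+v',\ w+w'+uv'^{\T}).$$
Let $\Gamma$ be the subgroup of integer triples and $X=G/\Gamma$. Then $X_\ab=\bT^d\times\bT^d$. The group $\SL(d,\bZ)$ acts by the automorphisms
$$g(u,v,w)=(gu,gv,gwg^\T).$$
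Its action on the center has finite kernel, and expands at twice the rate of the action on $X_\ab$.

\subsection{Bracket polynomials}

Let $\mu$ be a measure on $\SL(d,\bZ)$ with a finite exponential moment, whose support generates a Zariski dense subgroup. It is admissible on $X$, and $V_0=0$. For $a=(a',a'')\neq0$, the space $(aE)^\perp$ is defined by the equations $a'_iu+a''_iv=0$ for $1\leq i\leq d$.

Suppose $u,v\in\bR^d$ satisfy $pu+qv\notin\bZ^d$ for all non-zero $(p,q)\in\bZ^2$. By Theorem \ref{DiophThm}, the walk started at $(u,v,0)\Gamma$ equidistributes in $X$. The convergence is exponentially fast if, for some $\kappa>0$ and all such $(p,q)$,
$$\dist(pu+qv,\bZ^d)\geq\kappa(|p|+|q|)^{-1/\kappa}.$$

The map $(u,v,w)\Gamma\mapsto u\lfloor v\rfloor^\T-w$ from $X$ to $\bT^{d\times d}$ is well defined. It is continuous outside a null set and preserves Haar measure. Hence, when $g$ has law $\mu^n$, the $d^2$ numbers $(gu)_i\lfloor(gv)_j\rfloor$ become jointly equidistributed modulo $1$.

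\subsection{An invariant section}

\begin{proof}[Proof of Proposition \ref{CounterProp}]
Take $d=3$ above, and let $\mu=\delta_g$ for a hyperbolic matrix $g\in\SL(3,\bZ)$. Conditions (A1) and (A3) hold. Let $L$ be the action of $g$ on $\gog_2$. Its eigenvalues are squares or inverses of eigenvalues of $g$, so $L$ is hyperbolic too.

Choose a Borel section $\zeta:X_\ab\to X$. There is a bounded Borel function $h:X_\ab\to\gog_2$ with $g\zeta(y)=\exp(h(y)).\zeta(gy)$. Split $h=h^-+h^+$ along the contracting and expanding subspaces of $L$, and put
$$\psi=\sum_{j\geq1}L^{j-1}h^-\circ g^{-j}-\sum_{j\geq0}L^{-j-1}h^+\circ g^j.$$
Both series converge uniformly, and $\psi\circ g=L\psi+h$. So the section $\zeta'(y)=\exp(\psi(y)).\zeta(y)$ satisfies $g\zeta'(y)=\zeta'(gy)$.

The measure $\nu=\zeta'_*\rmm_{X_\ab}$ is therefore $g$-invariant and projects to $\rmm_{X_\ab}$. It is carried by a set that meets each fiber in one point, so $\nu\neq\rmm_X$.
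\end{proof}

\begin{thebibliography}{BFLM11}

\bibitem[BDG16]{BDG16} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem[BFLM11]{BFLM11} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. \textbf{24} (2011), 231--280.

\bibitem[BG15]{BG15} B. Bekka and Y. Guivarc'h, \emph{On the spectral theory of groups of affine transformations of compact nilmanifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{48} (2015), 607--645.

\bibitem[BH]{BH} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.

\bibitem[BQ11]{BQ11} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. (2) \textbf{174} (2011), 1111--1162.

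\bibitem[BQ13a]{BQ13a} Y. Benoist and J.-F. Quint, \emph{Stationary measures and invariant subsets of homogeneous spaces (II)}, J. Amer. Math. Soc. \textbf{26} (2013), 659--734.

\bibitem[BQ13b]{BQ13b} Y. Benoist and J.-F. Quint, \emph{Stationary measures and invariant subsets of homogeneous spaces (III)}, Ann. of Math. (2) \textbf{178} (2013), 1017--1059.

\bibitem[CS]{CS} O. Antol\'in Camarena and B. Szegedy, \emph{Nilspaces, nilmanifolds and their morphisms}, arXiv:1009.3825.

\bibitem[GT12]{GT12} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2) \textbf{175} (2012), 465--540.

\bibitem[HK18]{HK18} B. Host and B. Kra, \emph{Nilpotent structures in ergodic theory}, Mathematical Surveys and Monographs, vol. 236, Amer. Math. Soc., 2018.

\bibitem[HLL22a]{HLL22a} W. He, T. Lakrec and E. Lindenstrauss, \emph{Affine random walks on the torus}, Int. Math. Res. Not. IMRN (2022).

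\bibitem[HLL22b]{HLL22b} W. He, T. Lakrec and E. Lindenstrauss, \emph{Equidistribution of affine random walks on some nilmanifolds}, in: Analysis at Large, Springer, 2022.

\bibitem[HS22]{HS22} W. He and N. de Saxc\'e, \emph{Linear random walks on the torus}, Duke Math. J. \textbf{171} (2022), 1061--1133.

\bibitem[HS]{HS} W. He and N. de Saxc\'e, \emph{Semisimple random walks on the torus}, Ergodic Theory Dynam. Systems; arXiv:2204.11453.

\bibitem[W18]{W18} Z. Wang, \emph{Multi-invariant measures and subsets on nilmanifolds}, J. Anal. Math. \textbf{135} (2018), 123--203.

\end{thebibliography}

\end{document}
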